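\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\ld}[1]{\rightsquigarrow_{#1}}

\begin{document}

\title{Exotic open subsets of standard contact space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every odd dimension at least 5, standard contact Euclidean space contains a continuum of pairwise non-contactomorphic open subsets that are diffeomorphic to Euclidean space. In particular, there are uncountably many tight contact structures on $\R^{2n+1}$ for $n\ge 2$. The same construction gives a closed ball with convex boundary whose interior is exotic. These results answer two questions of Eliashberg. We also show that all of our open subsets have the standard symplectic vector space as their symplectization.
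\end{abstract}

\tableofcontents

\section{Introduction}

A contact structure on $\R^{2n+1}$ is \emph{exotic} if it is not contactomorphic to $\xi_{std}=\ker(dz-\sum y_i\,dx_i)$. This paper studies two problems about such structures: how many of them are tight, and whether they occur on open subsets of $(\R^{2n+1},\xi_{std})$ itself. Algebraic topology is of no help with either, since the underlying manifold is contractible.

Dimension three is completely understood. Bennequin \cite{Ben} found the first exotic structure. Eliashberg \cite{E93} proved that $\R^3$ has only countably many contact structures and that $\xi_{std}$ is the only tight one. So an open subset of $(\R^3,\xi_{std})$ that is diffeomorphic to $\R^3$ is standard. Uncountable families do exist on open 3-manifolds with more complicated ends, by work of Tripp \cite{Tripp}. In higher dimensions, overtwisted structures were constructed by Borman, Eliashberg, and Murphy \cite{BEM}. Fauteux-Chapleau and Helfer \cite{FH} used contact homology to find a countably infinite family of exotic tight structures on $\R^{2n+1}$ for each $n\ge2$.

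In \cite[Section 2]{E18}, Eliashberg asked whether higher-dimensional standard space has an open subset that is diffeomorphic but not contactomorphic to the whole space. He also asked whether this can happen for the interior of a closed ball with convex boundary. We answer both questions affirmatively and show that there are as many such open subsets as cardinality allows. As far as we know, no uncountable family of tight structures on $\R^{2n+1}$ was previously available, even without the requirement that they embed into $\xi_{std}$.

\subsection{Exotic open subsets}\label{ssec: main}

Throughout the paper $n\ge 2$. We fix an infinite set $\PP$ of odd primes, each of which is more than three times as large as the previous one. Our main result is the following.

\begin{theorem}\label{thm: main}
For every infinite subset $S\subset\PP$, there is an open subset $U_S\subset(\R^{2n+1},\xi_{std})$ such that
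\begin{itemize}
\item $U_S$ is diffeomorphic to $\R^{2n+1}$,
\item $U_S$ is not contactomorphic to $(\R^{2n+1},\xi_{std})$,
\item $U_S$ and $U_{S'}$ are contactomorphic if and only if $S$ and $S'$ differ by finitely many elements.
\end{itemize}
\end{theorem}

The contactomorphisms in this theorem need not extend to the ambient space or preserve co-orientations. Only countably many sets differ from a given $S$ by finitely many elements, and open subsets of a tight manifold are tight. So we obtain the following strengthening of the existence result in \cite{FH}.

\begin{corollary}\label{cor: tight}
Up to contactomorphism, $\R^{2n+1}$ has a continuum of tight contact structures.
\end{corollary}

Both results are false for $n=1$ by \cite{E93}. Their closest analog in smooth topology is the theorem of De Michelis and Freedman \cite{DF} that standard $\R^4$ contains uncountably many exotic copies of itself.

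We now outline the proof of Theorem \ref{thm: main}. The set $U_S$ is an increasing union of standard neighborhoods of Legendrian unknots. Each unknot sits in the next neighborhood as a \emph{clasp}: it passes twice over a point of the next unknot, with opposite signs. For $n=1$, the model for such a union is the Whitehead manifold \cite{Wh}. For $n\ge2$, clasps can be undone smoothly, and so the union is diffeomorphic to Euclidean space.

To tell the unions apart, we use an idea from Lazarev's work on flexible fillings \cite{La}. A Floer group attached to a contact manifold or a Legendrian usually depends on a filling. Lazarev showed that this dependence can be ruled out by degree, and that the required degrees can be \emph{created} by inserting zig-zags into a Legendrian. Here the role of the filling is played by a module over a partially wrapped Fukaya category. We insert twists, which shift degrees as zig-zags do, into a thin neck between the two sheets of a clasp. This makes the sheets differ in degree by any chosen $p\in\PP$. For large $p$ no differential can connect them, so the clasp multiplies a certain Poincar\'e polynomial by $1+t^p$, \emph{whichever module is used}; see Proposition \ref{prop: independence}. This independence is essential, because a contactomorphism $U_{S'}\cong U_S$ produces modules about which we know almost nothing. It forces all but finitely many of the factors $1+t^p$ for $S'$ to appear for $S$.

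The last step follows McMillan's construction of uncountably many contractible 3-manifolds \cite{McM}, with a polynomial in place of his integer-valued index. Shifts of Maslov degree have long been used to distinguish closed Legendrians and links \cite{Che,Tr,EES,BST}. Our composition rule, Proposition \ref{prop: rules}, is deduced from the gluing theorem of Ganatra, Pardon, and Shende \cite{GPS2}. It is analogous to the results of Ng and Rutherford \cite{NR} on satellites of Legendrian knots.

\subsection{Convex balls}

A closed hypersurface is \emph{convex} if some contact vector field is transverse to it. The next result answers the second of Eliashberg's questions.

\begin{theorem}\label{thm: convex}
There is a smoothly embedded closed ball $B\subset(\R^{2n+1},\xi_{std})$ with convex boundary such that $\Int B$ is not contactomorphic to $(\R^{2n+1},\xi_{std})$.
\end{theorem}

This is considerably easier than Theorem \ref{thm: main}. It needs only one clasp, together with the approximation theorem of Honda and Huang \cite{HH}.

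\subsection{Symplectizations}

Courte \cite{Cou1,Cou2} showed that the symplectization does not determine a closed contact manifold in dimension at least 5. His examples are distinguished by their diffeomorphism types or almost contact structures; see \cite{Iida} for recent work in dimension 3. The sets $U_S$ give open examples that have no such topological differences.

\begin{theorem}\label{thm: symplectization}
The symplectization of every $U_S$ is symplectomorphic to standard $\C^{n+1}$.
\end{theorem}

So a continuum of different tight structures on $\R^{2n+1}$ share one symplectization.

\medskip

Section \ref{sec: background} collects the results that we quote. In Section \ref{sec: clasps} we define clasps and compute their effect on modules. In Section \ref{sec: applications} we prove the three theorems above, assuming that clasps of every degree exist. These are constructed in Section \ref{sec: construction}. Section \ref{sec: problems} lists some questions that remain open.

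\section{Background}\label{sec: background}

\subsection{Neighborhoods of the unknot}\label{ssec: unknot}

Contact embeddings preserve co-orientations unless we say otherwise. A \emph{Darboux ball} is the image, under a contact embedding, of a compact domain in $\R^{2n+1}$ that is star-shaped for the dilations $(x,y,z)\mapsto(cx,cy,c^2z)$. The \emph{disc theorem} says that two contact embeddings of such a domain into a connected contact manifold differ by a compactly supported contact isotopy \cite[Section 2.6]{Ge}. The complement of a point in the standard sphere $S^{2n+1}$ is contactomorphic to $(\R^{2n+1},\xi_{std})$.

Let $Q=S^n\subset\R^{n+1}$. Give $J^1Q=T^*Q\times\R$ the contact form $dz-p\,dq$ and identify $Q$ with the zero section. Put
$$
N=\{|p|^2+z^2\le1\},\qquad s_c(q,p,z)=(q,cp,cz).
$$
We view $S^{2n+1}$ as the space of rays $[x:y]$ in $\R^{n+1}\times\R^{n+1}$, with contact structure $\ker(x\,dy-y\,dx)$. The map
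\begin{equation}\label{eqn: sigma}
\sigma:J^1Q\to S^{2n+1},\qquad \sigma(q,p,z)=[\,q:p+2zq\,]
\end{equation}
pulls $x\,dy-y\,dx$ back to $2(dz-p\,dq)$. It is a contactomorphism onto $\{x\ne0\}$ and sends $Q$ to the standard Legendrian unknot $\{y=0\}$. The scaling $s_c$ extends to the sphere as $[x:y]\mapsto[x:cy]$. For $c=-1$ we get a co-orientation reversing involution, which we call the \emph{mirror}.

Let $\Lambda\subset J^1Q$ be a Legendrian sphere and $q$ a regular value of the projection $\Lambda\to Q$, with preimages $a_1,\dots,a_r$. Along a path in $\Lambda$ from $a_i$ to $a_l$, the tangent planes of $\Lambda$ have a Maslov index relative to the cotangent fibers. For a generic front, this is the signed number of cusps on the path. It is independent of the path since $\Lambda$ is simply-connected. We write it as $\mu(a_l)-\mu(a_i)$ and call $\mu$ the \emph{Maslov potential}. This difference is even exactly when the projection has the same local degree at $a_i$ and $a_l$.

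\subsection{Partially wrapped Fukaya categories}\label{ssec: fukaya}

We work over $k=\mathbb{Q}$, with $\mathbb{Z}$-gradings and trivial background class. Our Liouville sectors are simply-connected and have $c_1=0$, so gradings are unique up to shift. A \emph{module} over a category is an $A_\infty$ functor to chain complexes. We use the following results.

\begin{enumerate}
\item[(W1)] \emph{Functoriality} \cite[Section 1]{GPS2}. A Liouville sector $Y$ with a stop $\Lambda$ in its ideal boundary has a category $\W(Y,\Lambda)$. It is covariant for inclusions of stopped sectors and invariant under contact isotopy of $\Lambda$. If $\Lambda$ is a closed Legendrian, then $\W(Y,\Lambda)$ is the category of the sector obtained by deleting a standard neighborhood of the ribbon $D^*\Lambda$. A component of the symplectic boundary, or a ribbon, with completion $F$ gives a functor $\W(F)\to\W(Y,\Lambda)$. It takes cocores to linking disks.

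\item[(W2)] \emph{Generation and stop removal} \cite[Section 1]{GPS2}. A Weinstein manifold with a Legendrian stop has a category generated by the cocores of the critical handles and the linking disks of the stop. Removing a component of the stop passes to the quotient by its linking disks.

\item[(W3)] \emph{Gluing} \cite[Theorem 1.28]{GPS2}. Suppose that $Y=Y_1\cup Y_2$ is split along a hypersurface that avoids $\partial Y$ and the stop and has a neighborhood $F\times T^*[0,1]$ with $F$ Weinstein. Then the homotopy pushout of the categories of $Y_1$ and $Y_2$ over $\W(F)$, taken with their stops, embeds fully faithfully into the category of $Y$.

\item[(W4)] \emph{Cotangent bundles} \cite{Ab,GPS3}. The category $\W(T^*Q)$ is generated by a fiber, whose endomorphism algebra is $k[u]$ with $u$ of degree $1-n$. The category of $\C^{n+1}$ stopped at the standard unknot is that of $T^*D^{n+1}$. It is generated by the linking disk, whose endomorphism algebra is $k$.

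\item[(W5)] \emph{Sheaves} \cite[Theorem 1.1]{GPS3}. Let $M$ be a real analytic manifold and $\Lambda\subset S^*M$ an analytic Legendrian. Modules over $\W(T^*M,\Lambda)$ correspond to sheaves on $M$ with microsupport at infinity in $\Lambda$. The value of a module on a cotangent fiber is the stalk, and its value on a linking disk is the microstalk. Microstalks at two points of a connected $\Lambda$ agree up to a shift by the difference of Maslov potentials \cite[Section 7.5]{KS}.
\end{enumerate}

For a module $V$ over $\W(T^*Q)$, let $|V|$ be its value on a cotangent fiber. We say that $V$ has \emph{finite rank} if $H^*|V|$ is finite-dimensional, and then we set
$$
P(V)=\sum_i\dim H^i|V|\;t^i.
$$
We consider these polynomials up to multiplication by powers of $t$. The \emph{width} of a Laurent polynomial is the difference between its highest and lowest exponents, with width $0$ for the zero polynomial. The width of $V$ is that of $P(V)$.

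Since $u$ has non-zero degree, there is only one module of rank one up to shift. We denote it by $k$. A module is \emph{trivial} if it is a direct sum of shifts of $k$.

\section{Patterns and clasps}\label{sec: clasps}

\subsection{Modules associated to a pattern}

Let $X=T^*Q\times\C_{\operatorname{Re}\le0}$. This is a Liouville sector with symplectic boundary $T^*Q$. Its ideal boundary contains the Legendrian $Q\times\{-\infty\}$, and we identify a standard neighborhood of this Legendrian with $J^1Q$.

A \emph{pattern} is a contact embedding $f:N\to\Int N$. Patterns can be composed. By (W1), each pattern gives two functors
$$
\W(T^*Q)\xrightarrow{\ in\ }\W(X,f(Q))\xleftarrow{\ out\ }\W(T^*Q).
$$
The first comes from the ribbon $f(N\cap\{z=0\})$ and the second from the boundary of $X$.

\begin{definition}
For modules $V,V'$ over $\W(T^*Q)$, we write $V\ld{f}V'$ if some module over $\W(X,f(Q))$ restricts to a shift of $V$ along $in$ and to a shift of $V'$ along $out$.
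\end{definition}

This is only a relation. For a given $V$, there may be many $V'$ or none.

\begin{definition}
A pattern $e$ is \emph{unknotted} if $\sigma\circ e=\theta\circ\sigma|_N$ for some contactomorphism $\theta$ of $S^{2n+1}$ that is contact isotopic to the identity.
\end{definition}

Compositions of unknotted patterns are unknotted. The next proposition contains all the Floer theory that we need.

\begin{proposition}\label{prop: rules}
Let $f$ and $g$ be patterns.
\begin{enumerate}
\item We have $V\ld{g\circ f}V''$ if and only if there is a module $V'$ with $V\ld{f}V'$ and $V'\ld{g}V''$.
\item If $V\ld{f}V'$ and $E$ is a graded vector space, then $E\otimes V\ld{f}E\otimes V'$.
\item Suppose that $V\ld{f}V'$ and that $q$ is a regular value of $f(Q)\to Q$ with preimages $a_1,\dots,a_r$. Up to an overall shift, $|V'|$ has a finite filtration whose graded pieces are $|V|[\mu(a_1)],\dots,|V|[\mu(a_r)]$, in some order.
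\item If $f$ is unknotted, then $k\ld{f}V'$ for some trivial module $V'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be either $X$ or $\C^{n+1}$, and let $g$ be a contact embedding of $N$ into the interior of the ideal boundary of $Y$. We first show that, up to Morita equivalence,
\begin{equation}\label{eqn: pushout}
\W(Y,gf(Q))\simeq\operatorname{hocolim}\Big(\W(X,f(Q))\xleftarrow{\ out\ }\W(T^*Q)\xrightarrow{\ in\ }\W(Y,g(Q))\Big).
\end{equation}
Deleting a standard neighborhood of the ribbon of $g(Q)$ gives a sector $Y'$ with $\W(Y')\simeq\W(Y,g(Q))$. The deleted piece is a copy of $X$, so $Y=X\cup Y'$ is split along a hypersurface with $F=T^*Q$. The ideal boundary of this copy of $X$ is a standard neighborhood of $g(Q)$, and we may use $g$ for its coordinates near $g(Q)$. For small $c$, the Legendrian $gs_cf(Q)$ lies in this neighborhood. It is isotopic to $gf(Q)$, so (W3) gives a fully faithful functor from the right side of \eqref{eqn: pushout} to the left.

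The convex completion of $Y$ is $T^*Q\times\C$ or $\C^{n+1}$, and neither has critical handles. By (W2), the left side is generated by the linking disks of $gf(Q)$ and those of $\partial Y$. The former come from the piece $X$ and the latter from $Y'$. This proves \eqref{eqn: pushout}.

So a module over the left side is the same as a pair of modules over the two pieces, with an isomorphism between their restrictions to $\W(T^*Q)$. The ribbon of the stop lies in the piece $X$ and $\partial Y$ lies in $Y'$. Hence, by (W1), the functor $in$ for $gf$ factors through $in$ for $f$, and for $Y=X$ the functor $out$ for $gf$ factors through $out$ for $g$. Since modules can be shifted, this proves (1). Statement (2) follows by tensoring a module with $E$.

For (3), we make $f(Q)$ analytic by a small isotopy. We also arrange that the points $a_i$ have different $z$-coordinates. View $J^1Q$ as the part of $S^*(Q\times\R)$ where the covector is positive on $\partial_z$. The sector $T^*(Q\times\R)$ has two boundary components, and $X$ is obtained by removing the stop at $z=-\infty$. By (W2) and (W5), a module over $\W(X,f(Q))$ is therefore a sheaf on $Q\times\R$ that has microsupport in $f(Q)$ and vanishes for $z\ll0$. Its stalk for $z\gg0$ is a shift of $|V'|$, and its microstalk is a shift of $|V|$. The line $\{q\}\times\R$ crosses the front $r$ times. At the crossing given by $a_i$, the stalks on the two sides fit into an exact triangle with the microstalk at $a_i$. By (W5), these microstalks are the complexes $|V|[\mu(a_i)]$, up to a common shift and the sign convention for $\mu$. This proves (3).

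For (4), apply \eqref{eqn: pushout} with $Y=\C^{n+1}$ and $g=\sigma$. Both $\sigma f(Q)$ and $\sigma(Q)$ are standard unknots. By (W4), $\W(\C^{n+1},\sigma f(Q))$ has a module whose value on the linking disk is one-dimensional. Its restriction to $\W(X,f(Q))$ shows that $k\ld{f}V'$, where $V'$ is restricted from a module over $\W(\C^{n+1},\sigma(Q))$. By (W4) again, every module over this last category is a direct sum of shifts of one that has rank one on the linking disk. So $V'$ is trivial.
\end{proof}

In particular, (3) shows that if $V\ld{f}V'$ and $V$ has finite rank or is zero, then the same is true of $V'$.

\subsection{Definition of clasps}

\begin{definition}\label{def: clasp}
A \emph{clasp of degree $j\ge0$} is an unknotted pattern $e$ such that some regular value of $e(Q)\to Q$ has exactly two preimages, and their Maslov potentials differ by $j$.
\end{definition}

Conjugating a clasp by the mirror gives a clasp of the same degree. Our main geometric result, which is proven in Section \ref{sec: construction}, is that the degree can be prescribed.

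\begin{theorem}\label{thm: clasps}
For every $j\ge0$, there is a clasp of degree $j$.
\end{theorem}

Clasps of odd degree are trivial from the viewpoint of smooth topology.

\begin{lemma}\label{lem: smooth}
If $e$ is a clasp of odd degree, then $e(N)$ lies in the interior of a smoothly embedded closed ball in $\Int N$.
\end{lemma}

\begin{proof}
The two preimages in Definition \ref{def: clasp} have opposite local degrees. So $e(Q)\to Q$ has degree zero and $e|_Q$ is null-homotopic in $\Int N$. For $n\ge2$, homotopic embeddings of $S^n$ into a simply-connected $(2n+1)$-manifold are isotopic \cite{Hae}. Hence $e(Q)$ lies in the interior of a ball. The same is true for $e(N)$, since an ambient isotopy shrinks it toward $e(Q)$.
\end{proof}

\subsection{Independence of the module}

For a finite set $T=\{p_1<\dots<p_r\}\subset\PP$, a \emph{chain of type $T$} is a composition $e_r\circ\dots\circ e_1$ in which $e_i$ is a clasp of degree $p_i$. The next proposition shows that the large degrees in a chain act on Poincar\'e polynomials in a way that does not depend on the module.

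\begin{proposition}\label{prop: independence}
Let $e$ be a chain of type $T$. Suppose that $V\ld{e}V'$, where $V$ has finite rank and width at most $w$. Then
$$
P(V')=R(t)\prod_{p\in T,\ p>2w+2}(1+t^p)
$$
for a Laurent polynomial $R$ of width at most $4w+3$. If $V=k$, then $P(V')=\prod_{p\in T}(1+t^p)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop: rules}(1), there are modules $V=V_0,V_1,\dots,V_r=V'$ with $V_{i-1}\ld{e_i}V_i$. By Proposition \ref{prop: rules}(3), $|V_i|$ is an extension of two shifts of $|V_{i-1}|$ that differ by $p_i$. So $V_i$ has finite rank, and its width exceeds that of $V_{i-1}$ by at most $p_i$.

The elements of $\PP$ below $p_i$ add up to less than $p_i/2$. Hence $V_{i-1}$ has width less than $w+p_i/2$. If $p_i>2w+2$, this is less than $p_i-1$. The connecting homomorphism of the extension maps $H^l|V_{i-1}|$ to $H^{l+1\pm p_i}|V_{i-1}|$, and so it vanishes. Therefore
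$$
P(V_i)=(1+t^{p_i})P(V_{i-1})\qquad\text{whenever }p_i>2w+2.
$$
Let $R=P(V_m)$, where $m$ is the number of elements of $T$ that are at most $2w+2$. These elements add up to at most $\frac32(2w+2)$, so $R$ has width at most $4w+3$. If $V=k$, we take $w=0$. Then $m=0$ and $R=1$.
\end{proof}

\begin{corollary}\label{cor: essential}
Let $e$ be a chain of type $T$. Then $k\ld{e}V'$ for a trivial module $V'$ with $P(V')=\prod_{p\in T}(1+t^p)$. Furthermore, $e(Q)$ is not contained in any Darboux ball in $\Int N$.
\end{corollary}

\begin{proof}
The first claim follows from Propositions \ref{prop: rules}(4) and \ref{prop: independence}. Suppose that $e(Q)$ lies in a Darboux ball in $\Int N$. By the disc theorem, a compactly supported contact isotopy moves it off the fiber over some $q\in Q$. By (W1), this isotopy does not change the relation $\ld{e}$. Then Proposition \ref{prop: rules}(3) with $r=0$ gives $V'=0$, which contradicts the first claim.
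\end{proof}

\section{Applications}\label{sec: applications}

In this section we assume Theorem \ref{thm: clasps} and deduce the results of the Introduction.

Let $S=\{p_1<p_2<\cdots\}\subset\PP$ be infinite. A \emph{tower of type $S$} is a contact manifold $U$ with contact embeddings $\kappa_i:N\to U$, $i\ge1$, such that
\begin{itemize}
\item $\kappa_i=\kappa_{i+1}\circ e_i$, where $e_i$ is a clasp of degree $p_i$,
\item $U$ is the union of the sets $K_i=\kappa_i(N)$.
\end{itemize}
Since $K_i\subset\Int K_{i+1}$, every compact subset of $U$ lies in some $\Int K_i$. If we reverse the co-orientation of $U$ and precompose each $\kappa_i$ with the mirror, we get another tower of type $S$.

\begin{proposition}\label{prop: towers}
If towers $U$ and $U'$ of types $S$ and $S'$ are contactomorphic, then $S'\setminus S$ is finite.
\end{proposition}

\begin{proof}
Let $\Phi:U'\to U$ be a contactomorphism. By the preceding observation, we can assume that it preserves co-orientations. We use primes for the data of $U'$.

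Choose $b$ with $\Phi(K_1')\subset\Int K_b$ and let $f=\kappa_b^{-1}\Phi\kappa_1'$. By Proposition \ref{prop: rules}(3), there is a number $w$ depending only on $f$ such that
\begin{equation}\label{eqn: width}
k\ld{f}V\quad\Longrightarrow\quad V\text{ has finite rank and width at most }w.
\end{equation}
Fix $p\in S'\setminus S$. We will show that $p\le4w+4$.

Choose $c$, then $d$, then $m$ so large that $p\in\{p_1',\dots,p_{c-1}'\}$ and
$$
g=(\kappa_c')^{-1}\Phi^{-1}\kappa_b,\qquad h=\kappa_d^{-1}\Phi\kappa_c',\qquad l=(\kappa_m')^{-1}\Phi^{-1}\kappa_d
$$
are patterns. Then
$$
gf=e'_{c-1}\cdots e'_1,\qquad hg=e_{d-1}\cdots e_b,\qquad lh=e'_{m-1}\cdots e'_c
$$
are all chains. We apply the results of Section \ref{sec: clasps} to each of them.

First consider $gf$. By Corollary \ref{cor: essential}, we have $k\ld{gf}E\otimes k$ for a graded vector space $E$ with Poincar\'e polynomial $\prod_{i<c}(1+t^{p_i'})$. By Proposition \ref{prop: rules}(1), there is a module $V$ with
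$$
k\ld{f}V,\qquad V\ld{g}E\otimes k.
$$
This module may depend on $c$, but \eqref{eqn: width} bounds its width by $w$.

Next consider $lh$. By Corollary \ref{cor: essential}, we have $k\ld{lh}V''$ for some $V''\ne0$. So there is a module $I$ with $k\ld{h}I$ and $I\ld{l}V''$. By Proposition \ref{prop: rules}(3), the first relation shows that $I$ has finite rank and the second shows that $I\ne0$. By Proposition \ref{prop: rules}(2),
$$
E\otimes k\ld{h}E\otimes I.
$$

Finally consider $hg$. Proposition \ref{prop: rules}(1) combines the relations above into $V\ld{hg}E\otimes I$. Since $hg$ is a chain whose type is a subset of $S$, Proposition \ref{prop: independence} gives
\begin{equation}\label{eqn: polynomials}
P(I)\prod_{i<c}(1+t^{p_i'})=R(t)\prod_{p''\in T}(1+t^{p''}),
\end{equation}
where $T\subset S$ is finite and $R$ has width at most $4w+3$. The left side is non-zero, and hence so is $R$.

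The left side of \eqref{eqn: polynomials} vanishes at the $p-1$ primitive roots of unity of order $2p$. None of these is a root of $1+t^{p''}$ for a prime $p''\ne p$, and $p\notin T$. So they are all roots of $R$. Therefore $p-1\le4w+3$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Using Theorem \ref{thm: clasps}, fix once and for all one clasp of each degree in $\PP$. Given $S=\{p_1<p_2<\cdots\}$, let $e_i$ be the chosen clasp of degree $p_i$ and write $\sigma e_i=\theta_i\sigma|_N$. Define
$$
\kappa_i=\theta_1^{-1}\cdots\theta_{i-1}^{-1}\,\sigma|_N:N\to S^{2n+1}.
$$
Then $\kappa_{i+1}e_i=\kappa_i$. So $U_S=\bigcup K_i=\bigcup\Int K_i$ is an open subset of $S^{2n+1}$ and a tower of type $S$. No $K_i$ is the whole sphere, and so by compactness neither is $U_S$. After deleting a point outside $U_S$, we can view $U_S$ as an open subset of $(\R^{2n+1},\xi_{std})$.

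By Lemma \ref{lem: smooth}, there are smooth closed balls $B_i$ with
\begin{equation}\label{eqn: balls}
K_i\subset\Int B_i,\qquad B_i\subset\Int K_{i+1}.
\end{equation}
By uniqueness of smooth embeddings of a disc, each $B_{i+1}\setminus\Int B_i$ is a product cobordism. Hence $U_S=\bigcup B_i$ is diffeomorphic to $\R^{2n+1}$.

Suppose that $U_S$ is contactomorphic to $(\R^{2n+1},\xi_{std})$. The latter has a co-orientation reversing automorphism, so we can assume that co-orientations are preserved. Then $\kappa_1(Q)$ lies in a Darboux ball in $U_S$, and this ball lies in some $\Int K_d$. This contradicts Corollary \ref{cor: essential} for the chain $e_{d-1}\cdots e_1$.

If $U_S$ and $U_{S'}$ are contactomorphic, then $S'\setminus S$ and $S\setminus S'$ are finite by Proposition \ref{prop: towers}. Conversely, $U_S$ is the direct limit of the sequence $N\xrightarrow{e_1}N\xrightarrow{e_2}\cdots$. Deleting an initial segment does not change the limit. If $S$ and $S'$ differ by finitely many elements, the two sequences agree after such deletions, and so $U_S\cong U_{S'}$.
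\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: convex}]
Take the ball $B_1$ from \eqref{eqn: balls}, for any $S$. Any closed hypersurface in a contact manifold can be made convex by a $C^0$-small isotopy \cite{HH,EP}. So we can replace $B_1$ by a ball $B$ with convex boundary such that $K_1\subset\Int B$ and $B\subset\Int K_2$. If $\Int B$ were standard, then $\kappa_1(Q)$ would lie in a Darboux ball in $\Int K_2$. This contradicts Corollary \ref{cor: essential} for $e_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: symplectization}]
Let $M$ be the symplectization of $U_S$. Its Liouville flow $Z^t$ is complete. We use repeatedly that an isotopy of symplectic embeddings of a compact simply-connected domain extends to a compactly supported Hamiltonian isotopy.

We first show that every compact set $C\subset M$ lies in a symplectically embedded round ball. Choose $i$ so that $C$ lies in the symplectization of $\Int K_i$. The boundary of $N$ is transverse to the contact vector field generating $s_c$, and so $\Int N\cong J^1Q$; see \cite[Section 2]{E18}. The symplectization of $J^1Q$ has Liouville form $r\,dz-(rp)\,dq$ with $r>0$. It is therefore symplectomorphic to the product of $T^*Q$ and a half-plane, and hence to $T^*Q\times\C$. So $C\subset\psi(D)$ for a symplectic embedding $\psi$ of a compact Liouville domain $D\subset T^*Q\times\C$ with core $Q\times\{0\}$.

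The image of the core is a subcritical isotropic sphere in $M$, and $M$ is diffeomorphic to $\R^{2n+2}$. A smooth isotopy moves this sphere into a small symplectic ball and carries its formal isotropic data along. By the existence and one-parameter h-principles for subcritical isotropic embeddings \cite[Section 12.4]{EM}, it is isotopic through isotropic spheres to one in that ball. This isotopy is Hamiltonian since $H^1(Q)=0$. So $\psi(Q\times\{0\})$ lies in the interior of a symplectically embedded ball $B$.

Let $Z_D^t$ be the Liouville flow of $D$. The maps $Z^t\psi Z_D^{-t}$, $t\ge0$, form an isotopy of symplectic embeddings of $D$. For large $t$, their image lies in $Z^t(B)$, which is again an embedded ball. Extending the isotopy, we see that $\psi(D)$ lies in an embedded ball, and hence so does $C$.

Next, any symplectic embedding $\beta:B^{2n+2}(r)\to M$ extends to all of $\C^{n+1}$. Indeed, $v\mapsto Z^t\beta(e^{-t/2}v)$ embeds the ball of radius $e^{t/2}r$, and its restriction to $B^{2n+2}(r)$ is isotopic to $\beta$. So $\beta$ extends to any larger ball, and we iterate. Thus every compact subset of $M$ lies in an embedded copy of $\C^{n+1}$.

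Now exhaust $M$ by compact sets $C_1\subset C_2\subset\cdots$. Given an embedding $\beta_i:B^{2n+2}(r_i)\to M$, choose an embedding $\chi:\C^{n+1}\to M$ whose image contains $C_i$ and the image of $\beta_i$. By the Alexander trick, $\chi^{-1}\beta_i$ extends to a symplectomorphism $\eta$ of $\C^{n+1}$. Let $\beta_{i+1}$ be the restriction of $\chi\eta$ to a ball of radius $r_{i+1}>r_i+1$ whose image contains $C_i$. The union of the $\beta_i$ is a symplectomorphism $\C^{n+1}\to M$.
\end{proof}

\section{Construction of clasps}\label{sec: construction}

We now prove Theorem \ref{thm: clasps}. We start with two graphical spheres in $J^1Q$ that are unlinked in $S^{2n+1}$ and join them by a thin neck. We then twist the neck to adjust the degree. The twist is performed by an ambient contactomorphism, so it cannot knot the resulting sphere.

\subsection{Two unlinked sheets}

Let $h:\R^n\to\R$ have $0$ as a regular value, with $\{h\ge0\}$ compact. We write $L_h\subset\R^{2n+1}$ for the closed embedded Legendrian with front $z=\pm h(x)^{3/2}$. Write $x=(x',x_n)$ and put
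$$
h_\pm(x)=1-(x_n\mp2)^2-|x'|^2,\qquad F_\pm=L_{h_\pm}.
$$
These are standard unknots that lie in disjoint Darboux balls $D_\pm$. They are joined by the isotropic segment
$$
\gamma=\{x'=0,\ |x_n|\le1,\ y=0,\ z=0\},
$$
which meets them only at its endpoints.

Let $q_0$ be the first coordinate function on $Q\subset\R^{n+1}$, and let $G_\pm\subset J^1Q$ be the 1-jets of $\pm q_0$.

\begin{lemma}\label{lem: dumbbell}
There is a contact embedding $\phi:\R^{2n+1}\to S^{2n+1}$ with $\phi(F_\pm)=\sigma(G_\pm)$ and $\phi(\gamma)\subset\sigma(J^1Q)$.
\end{lemma}

\begin{proof}
By \eqref{eqn: sigma}, $\sigma(G_\pm)$ consists of the rays $[\,q:\pm(v_0+q_0q)\,]$, where $v_0$ is the first basis vector. So the first $y$-coordinate $y_0$ is $\pm(1+q_0^2)$ there, and $\sigma(G_\pm)$ lies in the open hemisphere $H_\pm=\{\pm y_0>0\}$. Setting $y_0=\pm1$ identifies $H_\pm$ with standard $\R^{2n+1}$.

The sphere $G_\pm$ is isotopic to the zero section through 1-jets, so $\sigma(G_\pm)$ is a standard unknot in $S^{2n+1}$. Hence there is a contact embedding $\phi_\pm:D_\pm\to S^{2n+1}$ taking $F_\pm$ to $\sigma(G_\pm)$. We claim that its image can be put inside $H_\pm$. Choose a Darboux ball $D\subset H_\pm$ containing $\sigma(G_\pm)$ and a point $o\notin D$. The complement of $\sigma(G_\pm)$ is connected, so after a contact isotopy fixing this Legendrian, the image of $\phi_\pm$ misses $o$. Take a Darboux ball $D'\subset S^{2n+1}\setminus\{o\}$ containing $D$ and this image. Embed $D'$ into $H_\pm$, and use the disc theorem in $H_\pm$ to make this embedding the identity on $D$. Composing $\phi_\pm$ with it proves the claim.

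The images of $\phi_+$ and $\phi_-$ are now disjoint. Start with any contact embedding $\R^{2n+1}\to S^{2n+1}$. Apply the disc theorem to $D_+$, and then to $D_-$ in the complement of the image of $D_+$. This gives an embedding $\phi$ that restricts to $\phi_\pm$ on $D_\pm$.

Finally, the complement of $\sigma(J^1Q)$ is the $n$-sphere $\{x=0\}$, which misses $\sigma(G_\pm)$. Contact vector fields span every tangent space. So a generic small contact isotopy supported away from $\sigma(G_\pm)$ moves the arc $\phi(\gamma)$ off this sphere.
\end{proof}

For small $\delta>0$, choose a smooth function $a_\delta:\R\to\R$ with
$$
a_\delta(s)=1-(|s|-2)^2\ \text{ for }|s|\ge1+\delta^2,\qquad
0<a_\delta\le3\delta^2,\ \ |a_\delta'|\le3\ \text{ for }|s|\le1+\delta^2,
$$
depending continuously on $\delta$. Let $\Sigma_\delta=L_h$ for $h=a_\delta(x_n)-|x'|^2$. Interpolating linearly between $a_\delta(s)$ and $9-s^2$ gives a Legendrian isotopy from $\Sigma_\delta$ to a standard unknot. Over $|x_n|\ge1+\delta^2$, the sphere $\Sigma_\delta$ agrees with $F_+\cup F_-$. We call the remaining part its \emph{neck}. On the neck, $x'$, $y$ and $z$ are all $O(\delta)$, so the neck converges to $\gamma$ as $\delta\to0$.

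\subsection{Twisting the neck}

Choose a function $\beta:\R\to[0,1]$ that is $0$ on $(-\infty,-\frac12]$ and $1$ on $[\frac12,\infty)$. For $m\in\mathbb{Z}$, let $\rho_m$ be the time-one flow on $\R^{2n+1}$ of the contact Hamiltonian
$$
\frac{m\pi}{2}\,\beta(x_n)\,(x_1^2+y_1^2).
$$
Here we use that $n\ge2$, so that $x_1$ and $x_n$ are different coordinates. The flow is complete, preserves $x_n$, and rotates the $(x_1,y_1)$-plane through the angle $m\pi\beta(x_n)$. It has the following properties.
\begin{enumerate}
\item[(a)] It is the identity for $x_n\le-\frac12$. For $x_n\ge\frac12$, it multiplies $(x_1,y_1)$ by $(-1)^m$ and fixes the other coordinates. So it preserves $\Sigma_\delta\cap\{|x_n|\ge\frac12\}$.
\item[(b)] It fixes $\{x_1=y_1=0\}$ pointwise, and in particular fixes $\gamma$. Along this subspace, its differential is the rotation of the $(x_1,y_1)$-plane and the identity in the other directions.
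\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm: clasps}]
Let $\phi$ be as in Lemma \ref{lem: dumbbell}. Since $n\ge2$, there is a point $q\in Q$ that is not in the projection of the arc $\sigma^{-1}\phi(\gamma)$. Fix $m$. By (a) and (b), $\rho_m(\Sigma_\delta)$ consists of $F_+\cup F_-$ outside the neck, together with a twisted neck that converges to $\gamma$ as $\delta\to0$. So for all sufficiently small $\delta$,
$$
\Lambda_m=\sigma^{-1}\phi\,\rho_m(\Sigma_\delta)
$$
is a Legendrian sphere in $J^1Q$ whose neck has no points over $q$. Hence $q$ is a regular value of $\Lambda_m\to Q$ with exactly two preimages, $a_+\in G_+$ and $a_-\in G_-$. These points do not depend on $m$ or $\delta$. Let $\mu_m=\mu(a_+)-\mu(a_-)$, computed in $\Lambda_m$. By continuity, $\mu_m$ does not depend on the small parameter $\delta$.

To compare $\mu_m$ with $\mu_0$, we use the same $\delta$ for both. Choose a path in $\Sigma_\delta$ between the points corresponding to $a_-$ and $a_+$ that crosses the region $|x_n|\le\frac12$ once, along the curve $x'=0$, $z>0$. On this curve $x_1=y_1=0$. By (a) and (b), the same path lies in $\rho_m(\Sigma_\delta)$.

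Outside the region $|x_n|\le\frac12$, the two Legendrians have the same tangent planes along the path. Inside it, the tangent plane of $\Sigma_\delta$ is the sum of the $x_1$-axis and a Lagrangian plane in the remaining directions. By (b), the tangent plane of $\rho_m(\Sigma_\delta)$ is obtained by rotating the first summand through the angle $m\pi\beta(x_n)$. So the two paths of Lagrangian planes differ by a loop of Maslov index $\pm m$. The Maslov index of such a loop is preserved by the contact embedding $\sigma^{-1}\phi$. Therefore
\begin{equation}\label{eqn: degree}
\mu_m=\mu_0\pm m,
\end{equation}
where the sign depends only on conventions. Choose $m$ so that $\mu_m=j$.

It remains to turn $\Lambda_m$ into a pattern. Choose $c>0$ so that $\Lambda=s_c(\Lambda_m)$ lies in $\Int N$. Scaling does not affect the preimages of $q$ or their Maslov potentials. The sphere $\sigma(\Lambda)$ is Legendrian isotopic to $\phi\rho_m(\Sigma_\delta)$. This is the image of a standard unknot under the contact embedding $\phi\rho_m$, and so it is a standard unknot by the disc theorem. By isotopy extension, there is a contactomorphism $\theta$ of $S^{2n+1}$, isotopic to the identity, with $\theta\sigma(Q)=\sigma(\Lambda)$. After precomposing $\theta$ with the extension of a sufficiently small scaling, we have $\theta\sigma(N)\subset\sigma(\Int N)$. Then $e=\sigma^{-1}\theta\sigma|_N$ is an unknotted pattern with $e(Q)=\Lambda$. So $e$ is a clasp of degree $j$.
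\end{proof}

\begin{remark}
By \eqref{eqn: degree}, a full twist changes the degree by two, just as a zig-zag does in \cite[Section 5]{La}. There the zig-zags are spread along a closed hypersurface of the Legendrian, which makes it loose. That would destroy the modules needed in Corollary \ref{cor: essential}. Confining the modification to a thin neck shifts the degree and keeps the sphere unknotted.
\end{remark}

\section{Open problems}\label{sec: problems}

Our proof distinguishes the sets $U_S$ through infinitely many clasps, and it says little about the convex balls of Theorem \ref{thm: convex} beyond the fact that they are exotic.

\medskip
\noindent\textbf{Problem 1:} Does $(\R^{2n+1},\xi_{std})$ contain infinitely many closed balls with convex boundary whose interiors are pairwise non-contactomorphic?
\medskip

We also have no control over the contact germ along the boundary of these balls.

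\medskip
\noindent\textbf{Problem 2:} Which germs of convex spheres bound an exotic ball in $(\R^{2n+1},\xi_{std})$?
\medskip

Finally, the proof of Theorem \ref{thm: symplectization} relies on the fact that every compact subset of the symplectization lies in a subcritical domain inside it. It does not apply to closed manifolds.

\medskip
\noindent\textbf{Problem 3:} Are there non-contactomorphic structures in one almost contact class on $S^{2n+1}$ that have symplectomorphic symplectizations?

\end{document}
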